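\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{plain}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}

\newcommand{\gw}{\omega}
\newcommand{\gL}{\Lambda}
\newcommand{\gs}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar\partial}
\newcommand{\N}{\nabla}
\newcommand{\DD}{\mathcal D}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\euc}{\mathrm{euc}}
\newcommand{\IP}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
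\DeclareMathOperator{\Null}{Null}

\begin{document}

\title{Pluriclosed flow with surgery on complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that pluriclosed flow with arbitrary initial data performs the minimal model program on every compact complex surface, except possibly those whose minimal model is of class VII with $b_2>0$. At each noncollapsed singular time the flow contracts disjoint $(-1)$-curves in the Gromov-Hausdorff sense and continues uniquely on the blowdown. On K\"ahler manifolds of any dimension we identify the singular set of the flow with the null locus of the limiting class. The proofs extend the Ricci potential estimates of Apostolov-Fu-Streets-Ustinovskiy to settings with no Ricci potential. One of these estimates becomes a contraction principle, which replaces the comparison principle of K\"ahler-Ricci flow.
\end{abstract}

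\maketitle

\section{Introduction}

The K\"ahler-Ricci flow offers an analytic route to birational classification. It exists for as long as its cohomology class is K\"ahler \cite{TZ}, it becomes singular along an analytic set determined by the limiting class \cite{CT}, and in the program of Song-Tian \cite{SoT} it passes through singularities by taking the steps of the minimal model program. For surfaces this last point is a theorem of Song-Weinkove \cite{SW1,SW2}. Many complex surfaces carry no K\"ahler metric, but all compact ones carry pluriclosed metrics. This led Streets-Tian to introduce the \emph{pluriclosed flow} \cite{ST1,ST2}, and to a conjectural geometrization of complex surfaces \cite{St2}. The first task of such a program is to reach a minimal model. On a surface containing a $(-1)$-curve every solution is singular in finite time, and as far as we know no solution with non-K\"ahler initial metric has been continued past such a time.

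In this paper we construct the flow with surgery, and prove its uniqueness, on all compact complex surfaces outside one class (Theorem \ref{t:main}). The closest earlier result is the recent theorem of Streets \cite{St4} that on K\"ahler manifolds the flow exists up to the time predicted by cohomology. His estimates hold before that time, and ours concern what happens at and after it. Global existence is also known on various minimal non-K\"ahler surfaces \cite{GJS,SWa,FSV}.

Our method comes from the work of Apostolov-Fu-Streets-Ustinovskiy \cite{AFSU} on the generalized K\"ahler Calabi-Yau problem. There the velocity of the flow is the differential of a one-form built from a Ricci potential, and the norm of this one-form is a subsolution of the heat equation. The Ricci potential is moreover a difference of two solutions of the dilaton flow, each with its own scalar curvature monotonicity. We have neither a second complex structure nor trivial canonical bundles, but we will see that both mechanisms survive in a more general form.

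\subsection{Pluriclosed flow and surgery}

A Hermitian metric $\gw$ on a complex manifold $(M,J)$ is \emph{pluriclosed} if $dd^c\gw=0$. With $\rho_B$ the Ricci form of the Bismut connection, pluriclosed flow is the equation
\begin{equation}\label{f:PCF}
\del_t\gw=-2\rho_B^{1,1}.
\end{equation}
The following is patterned on the canonical surgical contractions of \cite{SW1,SW2}.

\begin{defn}\label{d:through}
Let $\pi:M\to N$ be the blowup of a compact connected complex manifold of dimension $n\geq2$ at a finite set $S$, and let $E=\pi^{-1}(S)$. A solution of \eqref{f:PCF} on $M\times[0,T)$ \emph{flows through $\pi$} if:
\begin{enumerate}
\item As $t\nearrow T$, $\gw_t$ converges in $C^\infty_{loc}$ to a metric $\gw_T$ on $M\setminus E=N\setminus S$.
\item The metric completion $(N,d_T)$ of $(N\setminus S,g_T)$ is $N$ with its usual topology, and $(M,g_t)\to(N,d_T)$ in the Gromov-Hausdorff sense as $t\nearrow T$.
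\item There is a unique maximal admissible continuation $\gw_t$, $t>T$, and $(N,g_t)\to(N,d_T)$ in the Gromov-Hausdorff sense as $t\searrow T$.
\end{enumerate}
An \emph{admissible continuation} is a smooth solution of \eqref{f:PCF} on $N\times(T,T')$ which tends to $\gw_T$ in $C^\infty_{loc}(N\setminus S)$ as $t\searrow T$, and which for $t$ near $T$ satisfies, on a fixed coordinate ball about each point of $S$,
\begin{equation}\label{f:admissible}
\gw_t\geq C^{-1}\gw_{\euc},\qquad \gw_t=(d\gamma_t)^{1,1},\qquad |\gamma_t|_{\euc}\leq C|z|^{\kappa-1},
\end{equation}
for some smooth real one-forms $\gamma_t$ and constants $C>0$, $\kappa\in(0,1]$.
\end{defn}

For a K\"ahler metric one may take $\gamma_t=d^c\varphi_t$, so \eqref{f:admissible} is a H\"older condition on the potential. In the K\"ahler theory, continuation and uniqueness rest on pluripotential theory and the comparison principle. Neither is available for \eqref{f:PCF}, which does not reduce to a scalar equation.

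\subsection{Transgression and a contraction principle}

Our substitute is the following. The gradient estimate of \cite{AFSU} concerns one variation of a solution, its time derivative. We show that it holds for every exact variation. Here a \emph{lift} of a solution is a family of real two-forms with $\Omega_t^{1,1}=\gw_t$ and $\del_t\Omega=-2\rho_B$.

\begin{customthm}{\ref{t:contraction}}
Let $\Omega^s_t$ be a smooth family of lifts of solutions to \eqref{f:PCF} on a compact manifold, with $\del_s\Omega^s_0=da^s_0$. Then $\del_s\Omega^s_t=da^s_t$ for one-forms satisfying
$\sup|a^s_t|_{g^s_t}\leq\sup|a^s_0|_{g^s_0}$.
\end{customthm}

As in \cite{AFSU}, we will join two initial data by a path and run the flow from every point of the path. The theorem says that the path cannot get longer.

\subsection{The singular set}

Let $T<\infty$ be the maximal existence time. The \emph{singular set} $\Sigma$ is the complement of the largest open set on which $\gw_t$ converges in $C^\infty_{loc}$ to a Hermitian metric as $t\nearrow T$. If $M$ is K\"ahler then $\gw_0$ determines a class in $H^{1,1}(M,\mathbb R)$, and we set $\alpha=[\gw_0]-4\pi Tc_1(M)$. Its null locus $\Null(\alpha)$ is the union of the irreducible subvarieties $W$ of positive dimension with $\int_W\alpha^{\dim W}=0$.

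\begin{customthm}{\ref{t:null}}
For pluriclosed flow on a compact K\"ahler manifold, $\Sigma=\Null(\alpha)$.
\end{customthm}

For K\"ahler initial data this is due to Collins-Tosatti \cite{CT}, and we use their K\"ahler currents as barriers. The new difficulty is an upper bound for the scalar part $f$ of the potential. Following \cite{AFSU} we estimate $\del_tf$ by a maximum principle, with the weighted scalar curvature in place of the gradient of the Ricci potential.

\subsection{Flowing through a blowdown}

The surgery itself needs no K\"ahler hypothesis and works in all dimensions.

\begin{customthm}{\ref{t:surgery}}
Let $\pi:M\to N$ be as in Definition \ref{d:through}, and let $\gw_t$ solve \eqref{f:PCF} on $M\times[0,T)$, $T<\infty$. If $\Sigma\subset E$ and the area of every line in $E$ tends to zero, then $\gw_t$ flows through $\pi$.
\end{customthm}

Combining these results gives our main theorem.

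\begin{customthm}{\ref{t:main}}
Let $M_0$ be a compact complex surface which has no minimal model of class VII with $b_2>0$, and let $\gw_0$ be any pluriclosed metric on $M_0$. There are times $0=T_0<\dots<T_{k+1}\leq\infty$ and blowdowns $\pi_i:M_{i-1}\to M_i$ of disjoint $(-1)$-curves such that pluriclosed flow with initial data $\gw_0$ flows through $\pi_i$ at time $T_i$, for $1\leq i\leq k$, and is smooth on $M_i\times(T_i,T_{i+1})$, for $0\leq i\leq k$. Moreover:
\begin{enumerate}
\item If $M_0$ is K\"ahler of Kodaira dimension $-\infty$, then $T_{k+1}<\infty$ and the volume tends to zero as $t\nearrow T_{k+1}$.
\item Otherwise $T_{k+1}=\infty$ and $M_k$ is the minimal model of $M_0$.
\end{enumerate}
\end{customthm}

\subsection{Remarks on the remaining cases}

We do not prove Theorem \ref{t:main} when the minimal model is of class VII with $b_2>0$. The only missing ingredient there is the lower bound of Proposition \ref{p:lower}. We also do not describe the collapsed limit in item (1).

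\section{Background on pluriclosed flow}

\subsection{Fundamental definitions}

We set $\gw=g(J\cdot,\cdot)$, $Ja=-a\circ J$ on one-forms, and $d^cf=Jdf$. Norms are full contractions with the evolving metric unless indicated. We write $F=F'+F''$ for the $(1,1)$ and $(2,0)+(0,2)$ parts of a real two-form, and $\gL\Xi=\frac12\sum\Xi(e_i,Je_i,\ldots)$ for an orthonormal frame $e_i$. The Bismut connection is $\N^B=\N+\frac12g^{-1}H$, with $H=d\gw(J\cdot,J\cdot,J\cdot)$, and the Lee form is $\theta=\gL d\gw$. For a pluriclosed metric one has \cite{IP,GS}
\begin{equation}\label{f:identities}
\gL dJa=\dv a-\IP{\theta,a},\qquad \rho_B=-\tfrac12dd^c\log\gw^n+dJ\theta,\qquad \gL dJ\theta=-\tfrac16|H|^2.
\end{equation}
The heat operator along the flow is $\square=\del_t-\gL dd^c=\del_t-\Delta+\theta^\sharp$. With $H^2(X,Y)=\IP{i_XH,i_YH}$ and $\Delta_d=-dd^*-d^*d$, solutions of \eqref{f:PCF} satisfy \cite{ST2}
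\begin{equation}\label{f:GRF}
(\del_t+L_{\theta^\sharp})g=-2\Rc+\tfrac12H^2,\qquad(\del_t+L_{\theta^\sharp})H=\Delta_dH.
\end{equation}
A lift is determined by the free choice of $\Omega_0''$, and $d\Omega_t$ is independent of $t$. Throughout, $C$ and $c$ are positive constants which may change from line to line.

\subsection{The generalized metric}

The $(2,1)$-part of $d\Omega$ twists the $\delb$-operator of $T^{1,0}\oplus\Lambda^{1,0}$ and defines a holomorphic bundle $\QQ$. It contains $\Lambda^{1,0}$ as a holomorphic subbundle, and is the usual direct sum wherever $d\Omega=0$. The lift defines a Hermitian metric of fixed determinant on $\QQ$ by
\[
|V+\xi|_G=|i_V\Omega+\xi|_g.
\]
Thus an upper bound for $G$ amounts to two-sided bounds for $g$ and a bound for $\Omega''$. By \cite{JS,GJS}, which build on \cite{Bismut,St1}, $G$ solves the Hermitian-Yang-Mills flow with respect to $g_t$. In a holomorphic frame,
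\begin{equation}\label{f:HYM}
\square G=-2g^{\bar ji}\,\del_iG\,G^{-1}\del_{\bar j}G.
\end{equation}
The first three items below are the usual Bochner inequalities for this equation. The last is from \cite{St1} (cf.\ \cite[Lemma 6.2]{AFSU}).

\begin{lemma}\label{l:schwarz}
Let $p:M\to(Y,\gw_Y)$ be a holomorphic map to a compact Hermitian manifold. Wherever the logarithms are defined:
\begin{enumerate}
\item $\square\log\sum|s_j|^2_G\leq0$ for local holomorphic sections $s_j$ of a tensor power of $\QQ$.
\item $\square\log\gL p^*\gw_Y\leq C\gL p^*\gw_Y$, with $C$ depending only on a bound for the Chern curvature of $\gw_Y$.
\item $\square\log\tr_{\tilde G}G\leq C\gL p^*\gw_Y$ on any open set where $(\QQ,\tilde G)$ is the pullback of a Hermitian holomorphic bundle on $Y$.
\item $\square|\Omega''|^2\leq-c|H|^2$ on any open set where $d\Omega=0$.
\end{enumerate}
\end{lemma}

\begin{prop}\label{p:regularity}
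Fix $d\Omega$, and suppose $G$ is bounded on $U\times[0,\tau)$, with $\tau<\infty$. On compact subsets of $U$:
\begin{enumerate}
\item The $k$-th derivatives of $G$ are bounded by $C_kt^{-k/2}$.
\item Given bounds for all derivatives of $G(0)$ on $U$, all derivatives of $G$ are bounded.
\end{enumerate}
\end{prop}

\begin{proof}
On a small ball we may arrange $d\Omega=0$ by adding a fixed form to $\Omega''$. Item (1) is then the local estimate which is the main theorem of \cite{JS}. For (2), both $G$ and $G^{-1}$ are matrix subsolutions of the uniformly parabolic operator $\square$. Comparison with $G(x,0)+C(|x-x_0|^2+t)\mathrm{Id}$ gives $G(x_0,t)\leq G(x_0,0)+Ct$, and likewise for $G^{-1}$. Hence $|G(t)-G(0)|\leq Ct$. Interpolating with the case $k=2$ of (1) bounds the first derivatives of $G$. The right side of \eqref{f:HYM} is now bounded, and the Krylov-Safonov, $L^p$ and Schauder estimates apply to each entry.
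\end{proof}

\begin{cor}\label{c:time}
Let $(N,\gw_N)$ be a compact Hermitian manifold and $c>0$. There is $t_0>0$ such that every solution with $\gw_0\geq c\gw_N$ exists on $[0,t_0]$ and satisfies $\gL\gw_N\leq2n/c$ there.
\end{cor}

\begin{proof}
Lemma \ref{l:schwarz}(2) gives the bound for a uniform time. Lemma \ref{l:schwarz}(3) then bounds $G$, so no singularity occurs.
\end{proof}

\subsection{The dilaton flow}

Let $\phi$ solve the \emph{dilaton flow} $\square\phi=\frac16|H|^2$, and set
\begin{gather*}
R^{H,\phi}=R-\tfrac1{12}|H|^2+2\Delta\phi-|d\phi|^2,\\
\Rc^{H,\phi}=\Rc-\tfrac14H^2+\N^2\phi-\tfrac12(d^*H+i_{\N\phi}H).
\end{gather*}
By \cite[Proposition 1.1]{St3},
\begin{equation}\label{f:scalar}
\square R^{H,\phi}=2|\Rc^{H,\phi}|^2.
\end{equation}
Fix a volume form $\mu$ with Ricci form $\rho=-\frac12dd^c\log\mu$, and let
\[
v=\log(\gw^n/\mu),\qquad u=v-2\phi.
\]
From \eqref{f:identities} we get $\square v=\frac13|H|^2-2\gL\rho$. From \eqref{f:GRF} and \eqref{f:identities} we get $\del_tv=-R+\frac5{12}|H|^2-|\theta|^2$. Therefore (cf.\ \cite{St4})
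\begin{equation}\label{f:u}
\square u=-2\gL\rho,\qquad\del_tu=-R^{H,\phi}-|\theta-d\phi|^2.
\end{equation}

\section{A contraction principle}

\subsection{The transgression formula}

For a two-form $F$ let $\delta F=-d^*F-i_{\theta^\sharp}F$ and $H\cdot F=\frac12\sum H(\cdot,e_i,e_k)F(e_i,e_k)$.

\begin{lemma}\label{l:hodge}
If $F$ is a closed real two-form, then
\[
d^c\gL F-2J\gL dF'=\delta F+H\cdot(F'-F'').
\]
\end{lemma}

\begin{proof}
Let $P$ be any two-form with $P(J\cdot,J\cdot)=\varepsilon P$, $\varepsilon=\pm1$. Write $dP$ in terms of $\N^B$ and its torsion, and use $\frac12\sum H(e_i,Je_i,\cdot)=-J\theta$. This gives
\[
(\gL dP-d\gL P)(JX)=\varepsilon\sum(\N^B_{e_i}P)(e_i,X)-\varepsilon P(\theta^\sharp,X)+\sum H(JX,Je_i,e_k)P(e_i,e_k).
\]
The first two terms equal $\varepsilon(\delta P+H\cdot P)(X)$. Since $H$ has type $(2,1)+(1,2)$,
\[
H(X,Y,Z)=H(JX,JY,Z)+H(JX,Y,JZ)+H(X,JY,JZ),
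\]
and contracting with $P$ shows that the last term is $(1-\varepsilon)(H\cdot P)(X)$. Thus $d^c\gL P-J\gL dP=\varepsilon\delta P+H\cdot P$. Subtract the case $P=F''$ from the case $P=F'$, and use $dF''=-dF'$.
\end{proof}

\begin{prop}\label{p:transgression}
If $F$ is closed and $\del_s\gw=F'$, then $-2\del_s\rho_B=d(\delta F-H\cdot F)$.
\end{prop}

\begin{proof}
We have $\del_s\log\gw^n=\gL F$ and $\del_s\theta=\gL dF'-\frac12\sum d\gw(e_i,e_k,\cdot)F'(e_i,e_k)$. As $F'$ is $J$-invariant, $J\del_s\theta=J\gL dF'+H\cdot F'$. By \eqref{f:identities},
\[
-2\del_s\rho_B=d(d^c\gL F-2J\gL dF'-2H\cdot F'),
\]
and Lemma \ref{l:hodge} finishes the proof.
\end{proof}

\subsection{Evolution of one-forms}

Along the flow define
\[
\DD a=(\del_t+L_{\theta^\sharp}-\Delta_d)a=\del_ta-\delta da-d\gL dJa,\qquad\dv_\phi a=\dv a-\IP{d\phi,a}.
\]
Note that $\DD df=d\square f$.

\begin{lemma}\label{l:bochner}
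Let $\phi$ solve the dilaton flow.
\begin{enumerate}
\item If $\DD a=H\cdot O(da)+m$, where $O$ is a symmetric involution of $\Lambda^2$, then
\[
\square|a|^2=-2|\N a-\tfrac12O(i_{a^\sharp}H)|^2+2\IP{m,a}.
\]
\item If $\DD a=H\cdot P+m$, then
\[
|\square\dv_\phi a|\leq C|\Rc^{H,\phi}|\,(|\N a|+|H||a|+|P|)+C|H||dP|+|\dv_\phi m|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The Bochner formula and \eqref{f:GRF} give, for any one-forms $a,b$,
\begin{equation}\label{f:product}
\square\IP{a,b}=-2\IP{\N a,\N b}-\tfrac12\IP{i_{a^\sharp}H,i_{b^\sharp}H}+\IP{\DD a,b}+\IP{a,\DD b}.
\end{equation}
Item (1) follows, because $\IP{a,H\cdot O(da)}=\IP{O(i_{a^\sharp}H),\N a}$. For (2) we compute as in \cite[\S2]{St3}. The variation formula for the divergence and the identity $\dv H^2=\frac16d|H|^2-\IP{d^*H,i_{(\cdot)}H}$ give
\[
\square\dv a=2\IP{\Rc-\tfrac14H^2,\N a}+\tfrac12\IP{d^*H,i_{a^\sharp}H}+\tfrac16\IP{d|H|^2,a}+\dv\DD a.
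\]
Subtract \eqref{f:product} with $b=d\phi$, and write $B=d^*H+i_{\N\phi}H$. Then
\[
\square\dv_\phi a=2\IP{\Rc-\tfrac14H^2+\N^2\phi,\N a}+\tfrac12\IP{B,i_{a^\sharp}H}+\dv_\phi\DD a.
\]
Finally, $\dv_\phi(H\cdot P)=-\frac12\IP{B,P}+\frac16\IP{H,dP}$.
\end{proof}

In particular, if $\square\Phi=0$ then $\square|d\Phi|^2\leq0$, and we have the estimate used in \cite{AFSU} for the Ricci potential:
\begin{equation}\label{f:gradient}
2(t-t')\sup_{M\times\{t\}}|d\Phi|^2\leq\sup_{M\times\{t'\}}\Phi^2,\qquad t'<t.
\end{equation}

\begin{thm}\label{t:contraction}
Let $\Omega^s_t$ be a smooth family of lifts of solutions to \eqref{f:PCF} on a compact manifold, with $\del_s\Omega^s_0=da^s_0$. Then $\del_s\Omega^s_t=da^s_t$ for one-forms satisfying
$\sup|a^s_t|_{g^s_t}\leq\sup|a^s_0|_{g^s_0}$.
\end{thm}

\begin{proof}
The form $F=\del_s\Omega$ is closed, since $d\Omega$ is constant in $t$. By Proposition \ref{p:transgression}, $F=dA$ with $A_t=a_0+\int_0^t(\delta F-H\cdot F)$. Solve $\square k=\gL dJA$ with $k(0)=0$, and put $a=A+dk$. Then $\del_tk=\gL dJa$, so $\DD a=-H\cdot da$. Lemma \ref{l:bochner}(1) gives $\square|a|^2\leq0$.
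\end{proof}

\section{The singular set}

In this section $\gw_t$ is a solution on a compact manifold, with maximal existence time $T<\infty$. We take $\mu=\gw_0^n$ and $\phi(0)=0$. By \eqref{f:scalar} and \eqref{f:u}, $u\leq C$.

\subsection{Localization of the singularity}

\begin{prop}\label{p:local}
Let $U\supset\Sigma$ be open. Suppose there is a lift with $\Omega_0=\hat\Omega_0+db_0$, where $\hat\Omega_0$ is closed and of type $(1,1)$ on $U$. Put $\hat\Omega_t=\hat\Omega_0-2t\rho$. Let $Z\subset U$ be compact, and suppose $\psi\in C^\infty(M\setminus Z)$ satisfies $\psi\leq0$, $\psi\to-\infty$ at $Z$, and
\[
\hat\Omega_T+dd^c\psi\geq c\gw_0\quad\text{on }U\setminus Z.
\]
Then $\Sigma\subset Z$.
\end{prop}

\begin{proof}
The flow and its lift are uniformly smooth near $M\setminus U$. By Lemma \ref{l:schwarz}(4), $\square|\Omega''|^2\leq-c|H|^2+C$ on $M$. The maximum principle gives
\[
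|\Omega''|\leq C,\qquad0\leq\phi\leq C,\qquad v\leq C.
\]
Interior parabolic estimates then bound $d\phi$ near $M\setminus U$.

\emph{Step 1: the reduction.} We use the one-form/scalar reduction of \cite{St1,AFSU,St4}. By \eqref{f:identities}, $\Omega_t=\hat\Omega_t+dA_t$ with $A_t=b_0+\int_0^t(d^cv-2J\theta)$. Solve
\[
\square f=v-n+\gL\hat\Omega_t,\qquad\square k=\gL dJA,
\]
with zero initial data, and let $b=A-d^cf+dk$. Then $\Omega=\hat\Omega+dd^cf+db$. Taking the trace gives
\begin{equation}\label{f:fdot}
\del_tf=v-\gL db,
\end{equation}
while $\del_tk=\gL dJb$. Since $\theta=\gL d(db)'+\gL d\hat\Omega'$, we find
\[
\del_tb=\mathcal Lb-2J\gL d\hat\Omega',\qquad\mathcal Lb:=d^c\gL db+d\gL dJb-2J\gL d(db)'.
\]
If $\beta=b^{1,0}$, then $d(db)'=-2\operatorname{Re}\delb\del\beta$, and $\gL\delb\del\beta$ has type $(1,0)$. It follows that $\mathcal L$ commutes with $J$. For $a=-Jb$ it also follows that $|d(da)'|=|d(db)'|=|d\gw-d\hat\Omega'|$. By Lemma \ref{l:hodge},
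\[
\DD a=H\cdot P+m,\qquad P=(da)'-(da)'',\qquad m=-2\gL d\hat\Omega'.
\]
Here $m=0$ on $U$, so $|m|+|\dv_\phi m|\leq C$. Also $|P|\leq2|\N a|$ and $|dP|\leq C(1+|H|)$.

\emph{Step 2: the estimate for $\del_tf$.} By Lemma \ref{l:bochner}(1), $|a|\leq C$. Both parts of that lemma then give
\begin{align*}
\square|a|^2&\leq-|\N a|^2+C(1+|H|^2),\\
|\square\dv_\phi a|&\leq C|\Rc^{H,\phi}|(|\N a|+|H|)+C(1+|H|^2).
\end{align*}
Fix $\eps>0$. Choosing first $A_1$ and then $A_2$ large, \eqref{f:scalar} yields
\[
\square\left(\eps R^{H,\phi}+\dv_\phi a-A_1|a|^2+A_2(\phi+t)\right)\geq0.
\]
Thus $\eps R^{H,\phi}+\dv_\phi a\geq-C_\eps$. By \eqref{f:identities} and \eqref{f:u},
\[
-\gL db=-\dv_\phi a+\IP{\theta-d\phi,a}\leq\eps\left(R^{H,\phi}+|\theta-d\phi|^2\right)+C_\eps=-\eps\,\del_tu+C_\eps.
\]
Inserting this in \eqref{f:fdot} and integrating in time,
\begin{equation}\label{f:fbound}
f\leq C_\eps-\eps u.
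\end{equation}

\emph{Step 3: the barrier.} On $M\setminus Z$ let $W=f+(T-t)u-\psi+Ct$. For $C$ large,
\[
\square W=2\phi-n+C+\gL(\hat\Omega_T+dd^c\psi)\geq c\gL\gw_0,
\]
since all terms are bounded off $U$. Also $W\to+\infty$ at $Z$. Lemma \ref{l:schwarz}(2) and the maximum principle give $\log\gL\gw_0\leq A_3W+C$ for some $A_3>0$. By the arithmetic-geometric mean inequality, $-u\leq nA_3W+C$. Now \eqref{f:fbound} and $u\leq C$ imply
\[
W\leq C_\eps+\eps nA_3W-\psi.
\]
With $\eps=1/(2nA_3)$ we get $W\leq C-2\psi$. Hence $\gL\gw_0$ is bounded on compact subsets of $M\setminus Z$. As $v$ is bounded above and $|\Omega''|$ is bounded, $G$ is bounded on these sets. Proposition \ref{p:regularity} gives $\Sigma\subset Z$.
\end{proof}

\subsection{K\"ahler backgrounds}

If $M$ is K\"ahler, the $\del\delb$-lemma gives $\gw_0=\hat\Omega_0+(db_0)'$ with $\hat\Omega_0$ a closed $(1,1)$-form. We use the closed lift $\Omega_0=\hat\Omega_0+db_0$, for which $[\Omega_t]=[\hat\Omega_t]\to\alpha$. These classes are K\"ahler for $t<T$, a consequence of \cite{DP} (see \cite[\S2.1]{St4}). So $\alpha$ is nef.

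\begin{thm}\label{t:null}
For pluriclosed flow on a compact K\"ahler manifold, $\Sigma=\Null(\alpha)$.
\end{thm}

\begin{proof}
On a complex $k$-plane one has $\gw^k\leq\Omega^k$. So if $W$ is irreducible of dimension $k>0$ and $\int_W\alpha^k=0$, then $\int_W\gw_t^k\to0$, and $W\subset\Sigma$. It remains to show $\Sigma\subset\Null(\alpha)$, and we may assume $\int_M\alpha^n>0$. By \cite[Theorem 1.1]{CT} and \cite{Bou}, $\alpha$ then contains a K\"ahler current $\hat\Omega_T+dd^c\psi$ with analytic singularities exactly along $\Null(\alpha)$. Apply Proposition \ref{p:local} with $U=M$.
\end{proof}

\subsection{Non-K\"ahler surfaces}

Let $M$ be a non-K\"ahler surface, $p:M\to Y$ the map to its minimal model, and $D$ the exceptional locus of $p$. Fix a Hermitian metric $\gw_Y$ on $Y$.

\begin{prop}\label{p:lower}
If $Y$ is not of class VII with $b_2>0$, then $\gL p^*\gw_Y\leq C$ on $M\times[0,T)$.
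\end{prop}

\begin{proof}
We may pass to a finite unramified cover. By the classification of surfaces \cite{BHPV,Te}, $Y$ is then a principal elliptic bundle over a curve of positive genus, an Inoue surface of type $S_M$ or $S^+$, or a primary Hopf surface. We omit $p^*$ from the notation.

In the elliptic and Inoue cases $Y$ has local coordinates $(z,w)$, a global semipositive form $\eta$ which is a flat or hyperbolic metric in the variable $z$, and Hermitian metrics $\gw^\eps=\eta+\eps\sqrt{-1}\,\vartheta\wedge\bar\vartheta$ (cf.\ \cite{TW}). With $y=\operatorname{Im}z$ and $m$ a constant, $\vartheta$ is respectively
\[
dw+q(z)dz,\qquad y^{1/2}dw,\qquad dw-y^{-1}(\operatorname{Im}w-m\log y)dz.
\]
Rescaling $w$ turns $\gw^\eps$ locally into $\gw^1$, with $q$ or $m$ multiplied by $\eps^{1/2}$. In the Inoue cases these metrics are locally homogeneous. So in all cases the Chern curvature of $\gw^\eps$ is bounded uniformly for $0<\eps\leq1$, and $\square\gL\gw^\eps\leq C_0(\gL\gw^\eps)^2$. Since $\eta$ has nonpositive curvature, Lemma \ref{l:schwarz}(1) applied to $dz$ gives $\gL\eta\leq C_1$. Choose $t_1<T$ with $T-t_1\leq(4C_0C_1)^{-1}$, and then $\eps$ with $\gL\gw^\eps\leq2C_1$ at time $t_1$. The maximum principle gives $\gL\gw^\eps\leq4C_1$ on $[t_1,T)$.

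In the Hopf case, \cite{GO} provides a function $\chi$ on $\mathbb C^2\setminus\{0\}$ which changes by a nonzero constant under the generator of the deck group, and for which $e^\chi$ is strictly plurisubharmonic. Thus $dd^c\chi+d\chi\wedge d^c\chi$ is a metric on $Y$. In normal form the generator has constant Jacobian, so $\mu_Y=e^{-2\lambda_0\chi}\gw_{\euc}^2$ descends to $Y$ for some $\lambda_0\in\mathbb R$. Solve $\square h=\gL dd^c\chi$ on $M$, with $h(0)=0$. Then $\chi+h$ is a multivalued solution of the heat equation, so $|d\chi+dh|\leq C$.

We now compare different solutions of the dilaton flow, as in \cite{AFSU}. For every real $\lambda$ the function $\phi+\lambda(\chi+h)$ solves the dilaton flow, and has a single-valued differential. Equations \eqref{f:scalar} and \eqref{f:u} are local, so they give $\del_t(u-2\lambda h)\leq C_\lambda$. Using both signs of $\lambda$,
\[
u+2|\lambda||h|\leq C_\lambda.
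\]
On the other hand, $u+\log(\mu/\mu_Y)+2\lambda_0h$ solves the heat equation on $M\setminus D$ and tends to $+\infty$ at $D$, so it is bounded below. Taking $|\lambda|>|\lambda_0|$ shows that $h$ is bounded on compact subsets of $M\setminus D$. Near each connected component of $D$ the function $\chi+h$ is single-valued, so the maximum principle bounds $h$ there too. Finally,
\[
\square e^{-h}=-e^{-h}(\gL dd^c\chi+|dh|^2)\leq-e^{-h}\gL(dd^c\chi+d\chi\wedge d^c\chi)+C(1+|d\chi|)\leq-c\gL\gw_Y+C.
\]
The maximum principle applied to $\log\gL\gw_Y+Ae^{-h}$, with $A$ large, finishes the proof.
\end{proof}

\begin{prop}\label{p:nonkahler}
Suppose $\gL p^*\gw_Y\leq C$. Then $\Sigma$ is a nonempty union of disjoint $(-1)$-curves whose areas tend to zero.
\end{prop}

\begin{proof}
Let $B\subset Y$ be a union of small disjoint balls about the points of $p(D)$. The groups $H^1(p^{-1}B,K_M)$ and $H^2(p^{-1}B,\mathcal O)$ vanish. The first gives a lift which is closed near $D$. The second gives $b_0$ such that $\hat\Omega_0=\Omega_0-db_0$ has type $(1,1)$ near $D$.

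On $M\setminus D$ the bundle $\QQ$ is pulled back from $Y$. Let $\tilde G$ be a metric pulled back from $Y$, and let $\tilde r$ be a smooth positive function on $Y\setminus p(D)$, equal to $|z|$ near $p(D)$. Since $\log|z|$ is plurisubharmonic, $\square\log\tilde r\leq C$. Since $(dp)^{-1}$ is meromorphic, $\log\tr_{\tilde G}G+A\log\tilde r$ tends to $-\infty$ at $D$ for $A$ large. By Lemma \ref{l:schwarz}(3) this function is bounded above. Thus $\Sigma\subset D$.

For a component $\Gamma$ of $D$ we have
\begin{equation}\label{f:area}
\int_\Gamma\gw_t=\int_\Gamma\hat\Omega_t=\int_\Gamma\gw_0+4\pi t\,K_M\cdot\Gamma.
\end{equation}
Let $E\subset\Sigma$ be the union of the components whose area tends to zero. They have $K_M\cdot\Gamma<0$, and the intersection form on $D$ is negative definite. Hence they are disjoint $(-1)$-curves. Let $s_E$ be a defining section of $E$, with any smooth norm. For small $\eps>0$, the form $\hat\Omega_T+\eps dd^c\log|s_E|^2$ extends smoothly across $E$ and has positive degree on every component of $D$. By \cite[Proposition 3.3]{DP}, it becomes positive near $D$ after adding $dd^c$ of a smooth function. Proposition \ref{p:local} gives $\Sigma=E$, and $\Sigma\neq\emptyset$ because $T$ is maximal.
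\end{proof}

\section{Flowing through a blowdown}

In \S\S\ref{ss:limit}--\ref{ss:unique} we assume that $\pi:M\to N$ is as in Definition \ref{d:through}, that $\Sigma\subset E$, and that the areas of lines in $E$ tend to zero. The points of $S$ are treated independently, so we write the proofs for one point. Choose coordinates centered there and defined on $B_2$, where $B_\varrho=\{r<\varrho\}$ and $r=|z|$. Let $V=\sum z^i\del_i$, and fix a Hermitian metric $\gw_N$ on $N$.

The first cohomology of the sheaf of holomorphic two-forms on $\pi^{-1}B_2$ vanishes. So $\del\gw_0=-\delb\varsigma$ there, for a $(2,0)$-form $\varsigma$. The closed holomorphic three-form $\del\varsigma$ descends to $B_2$, where it has a holomorphic primitive, so we may assume $\del\varsigma=0$. Cutting off $\varsigma$ gives a lift with $d\Omega=0$ near $\pi^{-1}\bar B_1$.

\subsection{The limit metric}\label{ss:limit}

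The radial estimate below is modelled on that of \cite{SW1}.

\begin{lemma}\label{l:before}
On $B_1\setminus\{0\}$, for $0\leq t\leq T$,
\begin{equation}\label{f:before}
|\Omega''|\leq C,\qquad c\,\gw_{\euc}\leq\gw\leq Cr^{-2}\gw_{\euc},\qquad|V|^2\leq Cr.
\end{equation}
Moreover, for $\varrho\leq1$,
\begin{equation}\label{f:mass}
\int_{B_\varrho}\tr_{\euc}\gw_t\,dV_{\euc}\leq C\varrho^{2n-2}(\varrho+T-t).
\end{equation}
\end{lemma}

\begin{proof}
The one-forms $dz^i$ and the vector fields $z^j\del_i$ extend holomorphically across $E$. So do the tensors $V\otimes\del_i$, since $V$ vanishes on $E$ and $\del_i$ has a simple pole. Apply Lemma \ref{l:schwarz}(1),(4) and the maximum principle on $\pi^{-1}\bar B_1$, whose boundary avoids $\Sigma$. This gives the first two assertions of \eqref{f:before}, and $|V|^2\tr_{\euc}\gw\leq C$. The third follows because $|V|^2\leq Cr^2\tr_{\euc}\gw$.

The form $\varkappa=dd^c\log r^2$ is smooth on the blowup, and its kernel is spanned by $V$. For $t<T$, Stokes' theorem and the Poincar\'e-Lelong formula give
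\begin{align*}
\varrho^{2-2n}\int_{B_\varrho}\gw\wedge(dd^cr^2)^{n-1}&=\int_{\del B_\varrho}\Omega\wedge d^c\log r^2\wedge\varkappa^{n-2}\\
&=\int_{B_\varrho}\gw\wedge\varkappa^{n-1}+4\pi\int_E\Omega\wedge\varkappa^{n-2}.
\end{align*}
The first integral on the last line is a multiple of $\int_{B_\varrho}|V|^2r^{-2n}dV_{\euc}\leq C\varrho$. The second is a multiple of the area of a line in $E$, which is affine in $t$ and vanishes at $T$. This proves \eqref{f:mass} for $t<T$, and the case $t=T$ follows in the limit.
\end{proof}

\begin{prop}\label{p:GH}
Item (2) of Definition \ref{d:through} holds.
\end{prop}

\begin{proof}
Let $\nu=\varrho+T-t$. By \eqref{f:mass} there is a radius in $[\varrho/2,\varrho]$ on whose sphere the bounded function $r^2\tr_{\euc}\gw$ has mean at most $C\nu$. Consider the intrinsic $g_t$-distance from a point of this sphere as a function on the unit sphere. Its gradient has $L^{2n}$ norm at most $C\nu^{1/2n}$. As $2n>2n-1$, Morrey's inequality bounds its oscillation by the same quantity. By \eqref{f:before}, radial segments in $B_\varrho$ have length at most $C\varrho^{1/2}$. Therefore the intrinsic diameter of $(B_\varrho\setminus\{0\},g_t)$ is at most $C\nu^{1/2n}$, for all $t\leq T$. At $t=T$, together with $\gw_T\geq c\gw_N$, this identifies the metric completion.

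Let $d_t^\varrho$ be the pseudodistance obtained by giving zero length to the parts of a path which lie over $B_\varrho$. Joining the first entry point of a path to its last exit point shows that $0\leq d_t-d_t^\varrho\leq C\nu^{1/2n}$. For fixed $\varrho$, $d_t^\varrho\to\pi^*d_T^\varrho$ uniformly. Hence $d_t\to\pi^*d_T$ uniformly.
\end{proof}

\subsection{Restarting the flow}

\begin{prop}\label{p:restart}
There is an admissible continuation, and $(N,g_t)\to(N,d_T)$ as $t\searrow T$.
\end{prop}

\begin{proof}
In this proof we translate time so that $T=0$. Let $\kappa=1/(2n+1)$. Constants are independent of $\eps$.

\emph{Step 1: approximation.} The coefficients of $\Omega_T$ are $O(r^{-2})$, so it is a closed current on $B_1$. Let $m_\eps$ be a standard mollifier. On $B_1\setminus\bar B_{1/4}$ write $\Omega_T=d\gamma$, and let $\zeta$ be a cutoff equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$. Define a smooth form on $N$ by
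\[
\Omega^\eps=\Omega_T*m_\eps\ \text{ on }B_{1/2},\qquad\Omega^\eps=\Omega_T+d\big(\zeta(\gamma*m_\eps-\gamma)\big)\ \text{ off }B_{1/3}.
\]
Then $\Omega^\eps\to\Omega_T$ in $C^\infty_{loc}(N\setminus S)$, and $d\Omega^\eps$ is independent of $\eps$ and vanishes on $B_1$. For small $\eps$ its $(1,1)$-part $\gw^\eps$ is pluriclosed, with $\gw^\eps\geq c\gw_N$. Also $|(\Omega^\eps)''|_{g^\eps}\leq C$, since the inequality $|\Omega''(X,Y)|\leq C(|X|^2+|Y|^2)$ is preserved by averaging.

Put $s=r+\eps$. By \eqref{f:before} and \eqref{f:mass}, $\tr_{\euc}\gw^\eps$ is bounded both by $Cs^{-2}$ and by $C\eps^{-2n}s^{2n-1}$. The geometric mean with weights $\frac{n-1}n$ and $\frac1n$ gives $\eps^2\tr_{\euc}\gw^\eps\leq Cs^{1/n}$. Writing $z=(z-x)+x$ inside the convolution, we find
\[
|V|^2_{g^\eps}\leq Cs+C\eps^2\tr_{\euc}\gw^\eps\leq Cs^{1/n},
\]
and hence
\begin{equation}\label{f:radial}
|V|^{4n}\tr_{\euc}\gw^\eps\leq C.
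\end{equation}

\emph{Step 2: estimates up to the initial time.} By Corollary \ref{c:time}, the flows starting at $\Omega^\eps$ exist on a common interval $[0,t_0]$, $t_0\leq1$, with $\gw^\eps_t\geq c\gw_N$. Let $\tilde r$ be smooth and positive on $N\setminus S$, and equal to $r$ on $B_1$. Lemma \ref{l:schwarz}(3) gives $\square\log(\tilde r^2\tr_{\tilde G}G)\leq C$, so $\tr_{\tilde G}G\leq C\tilde r^{-2}$. By Proposition \ref{p:regularity}(2), the flows are uniformly smooth on compact subsets of $(N\setminus S)\times[0,t_0]$.

Lemma \ref{l:schwarz}(4) now bounds $|\Omega''|$, and also the dilaton $\phi$ with $\phi(0)=0$. Lemma \ref{l:schwarz}(1), applied on $B_1$ to the tensors $V^{\otimes2n}\otimes\del_i$, shows that \eqref{f:radial} persists with a larger constant. Therefore
\begin{equation}\label{f:after}
|V|\leq Cr^\kappa,\qquad\operatorname{diam}_{g^\eps_t}B_\varrho\leq C\varrho^\kappa.
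\end{equation}

\emph{Step 3: smoothing at the point.} Take $\mu=\gw_N^n$, so that $-C\leq v\leq C-2n\log\tilde r$. Let $\square\Phi=0$ with $\Phi(0)=v(0)$. By \eqref{f:u}, $|\Phi-v|\leq C$, so $\Phi$ can play the part of the Ricci potential. Let $m(t)=\sup|\Phi(\cdot,t)|$. Every point of $B_\varrho$ is within distance $C\varrho^\kappa$ of $\del B_\varrho$, so \eqref{f:gradient} with $t'=t/2$ gives
\[
m(t)\leq C-2n\log\varrho+C\varrho^\kappa t^{-1/2}m(t/2).
\]
Choosing $C\varrho^\kappa=\frac12t^{1/2}$ yields $m(t)\leq C\log(2/t)+\frac12m(t/2)$. For each $\eps$ the function $m$ is bounded, so we may iterate to get $m(t)\leq C\log(2/t)$. With $\gw^\eps_t\geq c\gw_N$ and $|\Omega''|\leq C$, this bounds $G$ on $N\times[t,t_0]$ for every $t>0$.

\emph{Step 4: the limit.} By Proposition \ref{p:regularity}, a subsequence converges to a solution which is smooth on $N\times(0,t_0]$ and on $(N\setminus S)\times[0,t_0]$, and which satisfies \eqref{f:after}. The last paragraph of the proof of Proposition \ref{p:GH} gives the Gromov-Hausdorff convergence. Let $X=r\del_r$. On $B_1$,
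\[
|i_X\Omega_t|_{\euc}\leq C|V|(\tr_{\euc}\gw_t)^{1/2}\leq Cr^{\kappa-1}.
\]
So the radial primitive $\gamma_t(z)=\int_0^1(i_X\Omega_t)(sz)\,ds$ of $\Omega_t$ satisfies \eqref{f:admissible}.
\end{proof}

\subsection{Uniqueness}\label{ss:unique}

Define the \emph{length} of a piecewise smooth path $\Omega^s$ of lifts of pluriclosed metrics, with $\del_s\Omega^s=da^s$, to be $\int\sup|a^s|_{g^s}\,ds$.

\begin{prop}\label{p:unique}
Any two admissible continuations agree.
\end{prop}

\begin{proof}
Given an admissible continuation, set $\Omega_t=\Omega_T-2\int_T^t\rho_B$ on $N\setminus S$. Near the point, $\Omega_t-d\gamma_t$ is closed and has no $(1,1)$-part. It is therefore the real part of a closed holomorphic two-form, which extends by Hartogs' theorem. This form is bounded as a distribution on an annulus, uniformly in $t$, and hence is uniformly bounded on a smaller ball. Adding its radial primitive to $\gamma_t$, we may assume that $\Omega_t$ is a smooth lift on $N$, with $\Omega_t=d\gamma_t$ near the point. We rescale the coordinates so that this and \eqref{f:admissible} hold on $B_1$.

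Let $\Omega^1_t,\Omega^2_t$ be two such lifts. Their difference is closed, its class is constant in $t$, and it tends to zero off $S$. As $H^2(N,\mathbb R)$ injects into $H^2(N\setminus B_\varrho,\mathbb R)$, the difference is exact.

\emph{Step 1: a primitive.} Fix a small $\varrho>0$. On $N\setminus B_\varrho$ choose primitives $a_t'$ of $\Omega^2_t-\Omega^1_t$ which tend to zero uniformly as $t\searrow T$. On the simply connected annulus $\bar B_{2\varrho}\setminus B_\varrho$ we have $\gamma_t^2-\gamma_t^1-a_t'=dh_t$, where $|h_t|+\varrho|dh_t|_{\euc}\leq C\varrho^\kappa$ for $t$ near $T$. Cutting off $h_t$ gives a smooth primitive $a_t$ on $N$, with
\[
|a_t|_{\euc}\leq Cr^{\kappa-1}\ \text{ on }B_{2\varrho},\qquad a_t=a_t'\ \text{ off }B_{2\varrho}.
\]

\emph{Step 2: a short path.} For $0<\eps\leq1$ let $\psi=\zeta\,(r^2+\eps)^{\kappa/2}$, with $\zeta$ as above. It is uniformly bounded in $C^2$ off $B_{1/2}$. On $B_{1/2}$,
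\[
dd^c\psi\geq c(r^2+\eps)^{\kappa/2-1}\gw_{\euc},\qquad d\psi\wedge d^c\psi\leq\psi\,dd^c\psi.
\]
For small $\nu>0$ consider the piecewise linear path
\[
\Omega^1_t\ \longrightarrow\ \Omega^1_t+\nu\,dd^c\psi\ \longrightarrow\ \Omega^2_t+\nu\,dd^c\psi\ \longrightarrow\ \Omega^2_t.
\]
Along it the metrics are at least $c\gw_N$, with $c$ independent of $t,\varrho,\eps,\nu$. The first and last legs have length at most $C\int_0^\nu s^{-1/2}ds\leq C\nu^{1/2}$. On the middle leg, within $B_{2\varrho}$,
\[
|a_t|^2\leq C\nu^{-1}(r^2+\eps)^{1-\kappa/2}|a_t|^2_{\euc}.
\]
Where $r^2\geq\eps$ this is at most $C\nu^{-1}\varrho^\kappa$. Where $r^2\leq\eps$ the same holds if $\eps$ is small depending on $t$, because $a_t$ is smooth. So for $t$ near $T$ the path has length at most $C\nu^{1/2}+C\nu^{-1/2}\varrho^{\kappa/2}$. Choosing $\nu$, then $\varrho$, then $t$, we make this arbitrarily small.

\emph{Step 3: flowing the path.} By Corollary \ref{c:time}, the flows starting on these paths exist for a uniform time, and they depend smoothly on their initial data. By Theorem \ref{t:contraction}, for each fixed $t'>T$ near $T$ the forms $\Omega^1_{t'}$ and $\Omega^2_{t'}$ are joined by paths $\Omega^s$ of arbitrarily small length $\ell$. Let $\mathfrak m(s)=\int\Omega^s\wedge\gw_N^{n-1}$. For any $(2n-2)$-form $\xi$,
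\[
\Big|\del_s\int\Omega^s\wedge\xi\Big|=\Big|\int a^s\wedge d\xi\Big|\leq C_\xi\,\mathfrak m(s)^{1/2}\sup|a^s|_{g^s}.
\]
The case $\xi=\gw_N^{n-1}$ bounds $\mathfrak m$. The general case then gives $|\int(\Omega^2_{t'}-\Omega^1_{t'})\wedge\xi|\leq C_\xi\ell$. Thus $\Omega^1_{t'}=\Omega^2_{t'}$, and the solutions agree at all later times by uniqueness for smooth data.
\end{proof}

\subsection{Main results}

\begin{thm}\label{t:surgery}
Let $\pi:M\to N$ be as in Definition \ref{d:through}, and let $\gw_t$ solve \eqref{f:PCF} on $M\times[0,T)$, $T<\infty$. If $\Sigma\subset E$ and the area of every line in $E$ tends to zero, then $\gw_t$ flows through $\pi$.
\end{thm}

\begin{proof}
This follows from Propositions \ref{p:GH}, \ref{p:restart} and \ref{p:unique}.
\end{proof}

\begin{thm}\label{t:main}
Let $M_0$ be a compact complex surface which has no minimal model of class VII with $b_2>0$, and let $\gw_0$ be any pluriclosed metric on $M_0$. There are times $0=T_0<\dots<T_{k+1}\leq\infty$ and blowdowns $\pi_i:M_{i-1}\to M_i$ of disjoint $(-1)$-curves such that pluriclosed flow with initial data $\gw_0$ flows through $\pi_i$ at time $T_i$, for $1\leq i\leq k$, and is smooth on $M_i\times(T_i,T_{i+1})$, for $0\leq i\leq k$. Moreover:
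\begin{enumerate}
\item If $M_0$ is K\"ahler of Kodaira dimension $-\infty$, then $T_{k+1}<\infty$ and the volume tends to zero as $t\nearrow T_{k+1}$.
\item Otherwise $T_{k+1}=\infty$ and $M_k$ is the minimal model of $M_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider a smooth solution on a surface $M$ as in the statement, with maximal time $T<\infty$. If $M$ is not K\"ahler, Propositions \ref{p:lower} and \ref{p:nonkahler} verify the hypotheses of Theorem \ref{t:surgery}.

Suppose $M$ is K\"ahler and $\alpha^2>0$. By Theorem \ref{t:null} and \cite{CT}, $\Sigma$ is a nonempty finite union of curves $\Gamma$ with $\alpha\cdot\Gamma=0$. By \eqref{f:area}, $K_M\cdot\Gamma<0$, and by the Hodge index theorem their intersection matrix is negative definite. So they are disjoint $(-1)$-curves, and Theorem \ref{t:surgery} applies again.

Suppose $M$ is K\"ahler and $\alpha^2=0$. Then $\int\gw_t^2\leq\int\Omega_t^2\to0$. Moreover the Kodaira dimension is $-\infty$, since otherwise a multiple of $K_M$ is effective and $\alpha^2\geq\alpha\cdot[\gw_0]\geq[\gw_0]^2>0$.

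A blowdown preserves the Kodaira dimension and the parity of $b_1$, hence the K\"ahler property, and it lowers $b_2$. So after finitely many surgeries the volume collapses or the solution is immortal. In the second case \eqref{f:area} shows that $M_k$ has no $(-1)$-curves. If it is also K\"ahler then $K_{M_k}$ is nef, so its Kodaira dimension is nonnegative \cite{BHPV}. This proves (1) and (2).
\end{proof}

\begin{cor}
Let $M_0$ be a compact K\"ahler surface and $\gw_0$ any pluriclosed metric. If $M_0$ has Kodaira dimension zero, the flow with surgery converges smoothly to a Ricci-flat K\"ahler metric on the minimal model. If the minimal model has $c_1<0$, then $\gw_t/t$ converges to a K\"ahler-Einstein metric on it.
\end{cor}

\begin{proof}
Apply \cite[Theorems 1.2 and 1.3]{St4}, which give these conclusions for arbitrary pluriclosed data on K\"ahler manifolds with $c_1<0$ or $c_1=0$, to the solution on $M_k$.
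\end{proof}

\end{document}
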